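\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{eg}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Sym}{\operatorname{Sym}}

\title{On the normal bundles of submanifolds of projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\subset\PP^N$ be a smooth variety of dimension $n\geq2$, codimension $e$ and degree $d$, and let $a$ be the largest real number such that $\NN_X(-a)$ is nef. We bound the Betti numbers of $X$ below the middle dimension in terms of $d/a^e$, and we prove Lefschetz theorems for $X$ when $d<2a^e$. As an application of the method, we show that $X$ is a complete intersection if and only if its normal bundle is a direct sum of line bundles. This removes all restrictions on the codimension from theorems of Faltings and of Basili and Peskine.
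\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
All varieties are complex. In this paper $X\subset\PP^N$ is a smooth connected subvariety of dimension $n\geq2$, codimension $e\geq1$ and degree $d$. We write $H$ for its hyperplane class and $\NN$ for its normal bundle.

A basic problem of projective geometry is to find out how far $X$ can differ from a complete intersection. Below the middle dimension, a complete intersection has the cohomology of projective space. For arbitrary $X$ one has Barth's theorem:

\begin{theorem}[\cite{Bar70}]
The restriction $H^j(\PP^N,\CC)\to H^j(X,\CC)$ is an isomorphism for $j\leq n-e$.
\end{theorem}

This gives no information when $n-e<j<n$. The first such case is that of surfaces in $\PP^4$, where it is an old question whether the irregularity is bounded (see \cite{NR16}). In general, Lefschetz pencils bound $b_j(X)$ by a polynomial of degree $j+1$ in $d$. Our first aim is to show that, for $j<n$, the degree may be replaced by the following invariant, which can be much smaller.

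\begin{definition}
Let $a=a(X)$ be the infimum of $\deg Q/\deg f^*H$, taken over all nonconstant maps $f\colon C\to X$ from smooth projective curves and all quotient line bundles $Q$ of $f^*\NN$. The normalized degree of $X$ is
$$\lambda=\lambda(X)=d/a^e.$$
\end{definition}

Since $\NN(-1)$ is globally generated, we have $a\geq1$ and $\lambda\leq d$. We shall see that $\lambda\geq1$. A complete intersection of hypersurfaces of equal degree has $\lambda=1$.

\begin{theorem}\label{main}
With the notation above:
\begin{enumerate}
\item For $0\leq j<n$ we have $b_j(X)-b_{j-2}(X)\leq\lambda(\lambda-1)^j$. Moreover, $2q(X)\leq(\lambda-1)^2$.
\item Suppose that $\lambda<2$. Then $H^j(\PP^N,\CC)\to H^j(X,\CC)$ is an isomorphism for all $j<n$, and every finite-dimensional complex representation of $\pi_1(X)$ is trivial. If in addition $n\geq3$, then $\operatorname{Pic}(X)=\ZZ H$.
\end{enumerate}
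\end{theorem}

The constants depend neither on $n$ nor on $N$. In particular, surfaces of bounded normalized degree have bounded irregularity. This falls short of answering the question about surfaces in $\PP^4$, which we do not decide. The following examples show the scope of the theorem.

\begin{eg}
\leavevmode
\begin{enumerate}
\item Let $\phi\colon\PP^N\to\PP^N$ be a morphism given by forms of degree $m$ and transversal to $X$. Passing from $X$ to $\phi^{-1}(X)$ multiplies $a$ by $m$ and $d$ by $m^e$, so it preserves $\lambda$.
\item Let $Y\subset\PP^{j+1}$ be a smooth hypersurface of degree $s$, where $0<j<n$, and let $X=Y\times\PP^{n-j}$ in its Segre embedding. Then $\lambda\leq\binom njs$, and $b_j(X)-b_{j-2}(X)$ grows like $s^{j+1}$. So the exponent in Theorem \ref{main}(1) is optimal.
\item The threefold $\PP^1\times\PP^2\subset\PP^5$ has $\lambda\leq3$ and $b_2=2$. So the constant $2$ in Theorem \ref{main}(2) cannot be replaced by a number greater than $3$.
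\item Let $\mathcal F$ be the Horrocks--Mumford bundle \cite{HM73}. The zero locus of a general section of $\mathcal F(k)$ has $d=k^2+O(k)$ and $a\geq k-O(1)$. So surfaces which are not complete intersections can have $\lambda$ arbitrarily close to $1$.
\end{enumerate}
\end{eg}

The proof takes place on the formal neighbourhood of $X$. Differentiation in the ambient space shows that its cohomology in degree $j<n$ is a free module over the polynomial ring, of rank $b_j-b_{j-2}$. This description is essentially due to Ogus \cite{Ogu73}; compare also \cite{Lyu93}. We bound the rank by filtering according to the order of vanishing along $X$ and applying Morse inequalities to the graded pieces. For $j=0$, counts of this kind go back to Hartshorne \cite{Har68}, and related estimates appear in the work of Nori \cite{Nor83} and Bost \cite{Bos01}.

We next apply the method to the converse of the fact that a complete intersection has split normal bundle.

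\begin{question}\label{question}
Suppose that $\NN$ is a direct sum of line bundles. Is $X$ a complete intersection?
\end{question}

The assumption $n\geq2$ is necessary, as the twisted cubic shows. Faltings \cite{Fal81} gave a positive answer in small codimension, for summands of the form $\OO_X(a_i)$. Basili and Peskine \cite{BP93} treated arbitrary summands for surfaces in $\PP^4$ and threefolds in $\PP^5$. We know of no earlier answer for $e>n$. We answer Question \ref{question} in every codimension, with no condition on the summands.

\begin{theorem}\label{ci}
The following conditions are equivalent:
\begin{enumerate}
\item $X$ is a complete intersection;
\item $\NN$ is a direct sum of line bundles;
\item $\NN$ has a filtration by subbundles whose successive quotients are line bundles with first Chern class in $\QQ H\subset H^2(X,\QQ)$.
\end{enumerate}
\end{theorem}

\section{Preliminaries}

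\subsection{Notation}
We use the analytic topology, and we use GAGA without comment. Let $S=\CC[x_0,\dots,x_N]$, let $I$ be the ideal sheaf of $X$, and let $X_l$ be the subscheme defined by $I^l$. Thus $X_1=X$ and $I^l/I^{l+1}=\Sym^l\NN^*$.

Let $\pi\colon P=\PP(\NN)\to X$ be the bundle of one-dimensional quotients of $\NN$, and let $\xi$ be its tautological class. We write $H$ also for $\pi^*H$. The variety $P$ has dimension $N-1$, the class $\xi$ is ample, and $a$ is the largest number for which $\xi-aH$ is nef.

For a coherent sheaf $\mathcal F$ we put
$$\chi_j(\mathcal F)=\sum_{i=0}^j(-1)^{j-i}h^i(\mathcal F).$$
For an exact sequence $0\to\mathcal F'\to\mathcal F\to\mathcal F''\to0$, the long exact sequence gives
\begin{equation}\label{subadd}
\chi_j(\mathcal F)\leq\chi_j(\mathcal F')+\chi_j(\mathcal F'').
\end{equation}

\subsection{A vanishing lemma}
\begin{lemma}\label{vanish}
For each vector bundle $E$ on $X$ there is an integer $c$ such that
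$$H^j(X,\Sym^l\NN^*\otimes E(k))=0$$
for all $j<n$, $k\in\ZZ$ and $l\geq\max\{0,k+c\}$.
\end{lemma}
\begin{proof}
The group is dual to $H^{n-j}(P,\pi^*(K_X\otimes E^*)(l\xi-kH))$. By Fujita's vanishing theorem \cite[Theorem 1.4.35]{Laz04}, there is $l_0\geq0$ such that this vanishes whenever $(l-l_0)\xi-kH$ is nef. As $H$ and $\xi-H$ are nef, this covers all $l\geq l_0+\max\{0,k\}$. By Serre vanishing on $X$, there is $k_0\geq0$ such that the group also vanishes for $l<l_0$ and $k\leq-k_0$. Take $c=l_0+k_0$.
\end{proof}

\subsection{Morse inequalities}
\begin{theorem}[\cite{Dem96,Ang96}]\label{morse}
Let $F$ and $G$ be nef divisors on a projective manifold of dimension $M$, and let $0\leq q\leq M$. Then, as $k\to\infty$,
$$\chi_q(\OO(k(F-G)))\leq k^M\sum_{i=0}^q(-1)^{q-i}\frac{F^{M-i}\cdot G^i}{(M-i)!\,i!}+o(k^M).$$
\end{theorem}

To use this uniformly we need a standard estimate (see \cite[Example 1.2.33]{Laz04} and \cite{Kur06}). If $\mathcal G$ is a coherent sheaf on $P$ with support of dimension at most $s$, then $h^i(\mathcal G(kH-l\xi))=O((1+|k|+|l|)^s)$. A vector bundle $\mathcal E$ of rank $r$ on $P$ and the bundle $\OO_P^{\oplus r}$ have a common subsheaf with torsion cokernels. Therefore
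\begin{equation}\label{compare}
h^i(\mathcal E(kH-l\xi))=r\,h^i(\OO_P(kH-l\xi))+O\big((1+|k|+|l|)^{N-2}\big).
\end{equation}
Taking $\mathcal E=\OO_P(H)$ and $\mathcal E=\OO_P(\xi)$, we see that changing $k$ or $l$ by one changes these dimensions by $O((1+|k|+|l|)^{N-2})$.

\subsection{Flat bundles with a weight}
\begin{definition}
Let $w\in\QQ$. A flat bundle of weight $w$ on $X$ is a vector bundle $E$, together with trivializations over an open cover $\{U_\nu\}$ and linear forms $\ell_\nu$ without zeros on $U_\nu$, such that the transition matrices are locally of the form
\begin{equation}\label{transition}
s_\nu=\gamma\cdot(\ell_{\nu'}/\ell_\nu)^w\,s_{\nu'}.
\end{equation}
Here $\gamma$ is a constant invertible matrix, and any branch of the power is allowed.
\end{definition}

The bundle attached to a local system is flat of weight $0$. If $E$ is flat of weight $w$, then $E(k)$ is flat of weight $w+k$.

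\begin{lemma}\label{line}
A line bundle $L$ with $c_1(L)=wH$ in $H^2(X,\QQ)$ admits the structure of a flat bundle of weight $w$.
\end{lemma}
\begin{proof}
Choose $m>0$ with $mw\in\ZZ$ and $L^m(-mw)\in\operatorname{Pic}^0(X)$. The latter bundle has locally constant transition functions, so $L^m$ is flat of weight $mw$. After refining the cover, choose local frames of $L$ whose $m$-th powers are the given frames of $L^m$.
\end{proof}

\section{The cohomology of the formal neighbourhood}
In this section $E$ is a flat bundle of weight $w$ on $X$, and $0\leq j<n$.

\subsection{Differentiation}
A germ on $\PP^N$ of the form $\gamma(\ell_{\nu'}/\ell_\nu)^w$ is determined by its value at the base point. Hence the matrices \eqref{transition} extend canonically to germs along $X$, and the extensions satisfy the cocycle condition. They define compatible bundles $E_l$ on the schemes $X_l$, with exact sequences
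\begin{equation}\label{graded}
0\to\Sym^l\NN^*\otimes E(k)\to E_{l+1}(k)\to E_l(k)\to0.
\end{equation}
Put
$$M^j_k(E)=\varprojlim_l H^j(X_l,E_l(k)),\qquad M^j(E)=\bigoplus_{k\in\ZZ}M^j_k(E).$$
By Lemma \ref{vanish}, the maps of this inverse system are injective for $l\geq k+c$. So $M^j_k(E)=H^j(X_l,E_l(k))$ for $l$ large in terms of $k$, and $M^j_k(E)=0$ for $k\leq-c$.

Let $(s_\nu)$ be a local section of $E_{l+1}(k)$. The functions $\ell_\nu^{w+k}s_\nu$, defined locally on $\CC^{N+1}$ modulo $I^{l+1}$, are homogeneous of degree $w+k$ and differ from one another by constant matrices. The operator $\partial_i=\partial/\partial x_i$ maps $I^{l+1}$ into $I^l$. Thus
$$s_\nu\longmapsto\ell_\nu^{1-w-k}\,\partial_i(\ell_\nu^{w+k}s_\nu)$$
defines a $\CC$-linear map of sheaves $E_{l+1}(k)\to E_l(k-1)$. In this way $M^j(E)$ becomes a graded module over the Weyl algebra generated by the $x_i$ and the $\partial_i$. By Euler's formula, $\sum x_i\partial_i$ acts on $M^j_k(E)$ as multiplication by $w+k$.

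Let $W^j(E)\subset M^j(E)$ be the common kernel of the $\partial_i$, and put $r_j(E)=\dim W^j(E)$.

\begin{lemma}\label{free}
The multiplication map $S\otimes W^j(E)\to M^j(E)$ is an isomorphism. The space $W^j(E)$ is zero unless $w\in\ZZ$, in which case it lies in degree $-w$. In particular,
$$\dim M^j_k(E)=r_j(E)\frac{k^N}{N!}+O(k^{N-1}).$$
\end{lemma}
\begin{proof}
The grading is bounded below, so the $\partial_i$ are locally nilpotent. The operator $\Pi=\sum_\alpha(-1)^{|\alpha|}x^\alpha\partial^\alpha/\alpha!$ is therefore defined, and $\partial_i\Pi=0$ for every $i$. Taylor's formula $u=\sum_\alpha x^\alpha\Pi(\partial^\alpha u)/\alpha!$ gives surjectivity.

Suppose that $\sum x^\alpha u_\alpha=0$, with $u_\alpha\in W^j(E)$ not all zero. Choose $\alpha$ with $u_\alpha\neq0$ and $|\alpha|$ maximal. Applying $\partial^\alpha$ gives $u_\alpha=0$, a contradiction. This proves injectivity.

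Finally, an element of $W^j(E)$ of degree $k$ is killed by $\sum x_i\partial_i=w+k$.
\end{proof}

\begin{lemma}\label{zero}
If $E$ is attached to a local system $\mathbb V$, then $W^0(E)=H^0(X,\mathbb V)$. In particular $M^0(\OO_X)=S$. If $E$ is a line bundle with $M^0(E)\neq0$, then $w\in\ZZ$ and $E\cong\OO_X(w)$.
\end{lemma}
\begin{proof}
A formal function along $X$ which is homogeneous of degree zero is killed by all the $\partial_i$ if and only if it is locally constant. This gives the first assertion. In the situation of the last assertion, Lemma \ref{free} shows that $w\in\ZZ$ and that $E(-w)$ has a nonzero section which is locally constant in the given trivializations. Since $X$ is connected, this section has no zeros.
\end{proof}

\subsection{The rank}
The next statement is due to Ogus \cite{Ogu73}. We include a proof in our notation.

\begin{lemma}\label{rank}
We have $r_j(\OO_X)=b_j(X)-b_{j-2}(X)$.
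\end{lemma}
\begin{proof}
For $l>n$ let $\mathcal D_l$ be the de Rham complex with terms $\Omega^p_{\PP^N}/I^{l-p}\Omega^p_{\PP^N}$, where $I^s=\OO_{\PP^N}$ for $s\leq0$. It is a resolution of $\CC_X$. Indeed, take local coordinates $(z,y)$ with $X=\{y=0\}$, and grade $\mathcal D_l$ by the total degree in $y$ and $dy$. Contraction with $\sum y_i\,\partial/\partial y_i$ shows that the part of positive degree is acyclic, and the part of degree zero is $\Omega_X^\bullet$.

Now let $l$ be large, let $V$ be the span of $dx_0,\dots,dx_N$, and consider the complex
$$\mathcal A^p=\textstyle\bigwedge^pV\otimes\OO_{X_{l-p}}(-p)$$
with differential $\sum dx_i\wedge\partial_i$. By Lemma \ref{free}, for $p>0$ and $q<n$ we have
$$H^q(\mathcal A^p)=\textstyle\bigwedge^pV\otimes M^q_{-p}(\OO_X)=0.$$
The hypercohomology spectral sequence then gives $\mathbb H^j(\mathcal A)=M^j_0(\OO_X)$, which has dimension $r_j(\OO_X)$.

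Contraction with the Euler vector field gives an exact sequence of complexes
$$0\to\mathcal D_l\to\mathcal A\to\mathcal D_{l-1}[-1]\to0.$$
On $\{x_i\neq0\}$ it is split by the exterior product with $d\log x_i$, so its connecting maps are nonzero multiples of the cup product with $H$. We obtain an exact sequence
$$H^{j-2}(X)\xrightarrow{H}H^j(X)\to\mathbb H^j(\mathcal A)\to H^{j-1}(X)\xrightarrow{H}H^{j+1}(X).$$
The two outer maps are injective by the hard Lefschetz theorem.
\end{proof}

\section{Proof of Theorem \ref{main}}
Fix a rational number $b$ with $0<b<a$. The class $B=\xi-bH$ is ample on $P$. Put
$$\Lambda=\frac d{b^e},\qquad m_i=\frac{B^{e-1+i}\cdot H^{n-i}}{b^{e+i}}\quad(0\leq i\leq n).$$
The numbers $m_i$ are positive, $m_0=\Lambda$, and $\Lambda\to\lambda$ as $b\to a$.

\begin{proposition}\label{ineq}
Let $E$ be a flat bundle of rank $r$ and any weight. For $0\leq j<n$ we have
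$$\sum_{i=0}^j(-1)^{j-i}r_i(E)\leq r\sum_{i=0}^j(-1)^{j-i}m_i.$$
\end{proposition}
\begin{proof}
Write $\chi(k,l)=\chi_j(\Sym^l\NN^*\otimes E(k))$. By \eqref{subadd}, \eqref{graded} and Lemma \ref{vanish}, for large $k$ we have
\begin{equation}\label{sum}
\sum_{i=0}^j(-1)^{j-i}\dim M^i_k(E)\leq\sum_{l=0}^{2k}\chi(k,l).
\end{equation}
For $l\geq0$, the only nonzero direct image of $\OO_P(-(l+e)\xi)$ is $\Sym^l\NN^*\otimes\det\NN^*$, in degree $e-1$. Hence
$$\chi(k,l)=\chi_{j+e-1}\big(\mathcal E(kH-l\xi)\big),\qquad\mathcal E=\pi^*(E\otimes\det\NN)(-e\xi).$$
Define $\psi(t)=0$ for $t\geq1/b$, and for $0\leq t\leq1/b$ define
$$\psi(t)=\sum_{i=0}^j(-1)^{j-i}\frac{(1-bt)^{n-i}\,t^{e-1+i}}{(n-i)!\,(e-1+i)!}\,b^{e+i}m_i.$$
This function is continuous because $j<n$. We claim that
\begin{equation}\label{uniform}
\chi(k,l)\leq r\,k^{N-1}\psi(l/k)+o(k^{N-1})
\end{equation}
uniformly for $0\leq l\leq2k$.

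First fix a rational number $t\in[0,2]$, and take $l=tk$ with $k$ sufficiently divisible. If $t\leq1/b$, then
$$H-t\xi=(1-bt)H-tB$$
is a difference of nef classes. Since $H^{n+1}=0$ on $P$, inequality \eqref{uniform} follows from Theorem \ref{morse} and \eqref{compare}. If $t>1/b$, then $t\xi-H$ is ample. Since $j+e-1<\dim P$, inequality \eqref{uniform} follows from Kodaira vanishing and \eqref{compare}.

Next fix an integer $D>0$, and use the finitely many values $t\in\frac1D\ZZ\cap[0,2]$. Every pair $(k,l)$ in our range lies within distance $k/D+O_D(1)$ of a pair of the kind just treated. By the remark after \eqref{compare}, the values of $\chi$ at the two pairs differ by at most $Ck^{N-1}/D+O_D(k^{N-2})$, where $C$ does not depend on $D$. As $D$ is arbitrary and $\psi$ is uniformly continuous, the claim follows.

By \eqref{uniform}, the right side of \eqref{sum} is at most
$$r\,k^N\int_0^\infty\psi(t)\,dt+o(k^N)$$
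when $b\geq1/2$. For smaller $b$ the same argument applies, with the upper limit $2k$ replaced by $\lceil1/b\rceil k$. The beta integral
$$\int_0^{1/b}\frac{(1-bt)^{n-i}\,t^{e-1+i}}{(n-i)!\,(e-1+i)!}\,dt=\frac1{N!\,b^{e+i}}$$
and Lemma \ref{free} now give the assertion.
\end{proof}

\begin{lemma}\label{ratio}
For $1\leq i\leq n$ we have $m_i\leq(\Lambda-1)m_{i-1}$. In particular $\lambda\geq1$.
\end{lemma}
\begin{proof}
By the Khovanskii--Teissier inequalities \cite[Example 1.6.4]{Laz04}, the ratios $m_i/m_{i-1}$ do not increase with $i$. So it suffices to treat $i=1$.

Let $C\subset\PP^{e+1}$ be a general linear curve section of $X$. Its normal bundle is $\NN|_C$. Write the Harder--Narasimhan slopes of this bundle as $d\alpha_1,\dots,d\alpha_e$, each slope being repeated according to the rank. Then $\alpha_s\geq a>b$ for all $s$, and
$$\frac{m_1}{m_0}=\frac{c_1(\NN)\cdot H^{n-1}-ebd}{bd}=\sum_{s=1}^e\Big(\frac{\alpha_s}b-1\Big)\leq\prod_{s=1}^e\frac{\alpha_s}b-1.$$
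It remains to show that $\prod\alpha_s\leq d$.

Filtering the forms of degree $k$ on $\PP^{e+1}$ by their order along $C$ gives
$$\binom{k+e+1}{e+1}\leq\sum_{l\geq0}h^0\big(C,\Sym^l\NN^*(k)|_C\big).$$
Tensor products and symmetric powers of semistable bundles on $C$ are semistable \cite[Corollary 6.4.14]{Laz04}. So the bundles on the right are filtered by semistable bundles whose slopes, counted with rank, are the numbers $d(k-\alpha\cdot y)$ for $y\in\ZZ_{\geq0}^e$.

A semistable bundle of slope $\mu<0$ has no sections. If $\mu\geq0$, twisting down by $\lfloor\mu\rfloor+1$ points shows that $h^0$ is at most $\mu+1$ times the rank. The right side is therefore at most
$$\sum_{\alpha\cdot y\leq k}\big(d(k-\alpha\cdot y)+1\big)=\frac d{\prod\alpha_s}\cdot\frac{k^{e+1}}{(e+1)!}+O(k^e).$$
Letting $k\to\infty$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $r_j=r_j(\OO_X)$. By Lemma \ref{rank} we have $r_j=b_j(X)-b_{j-2}(X)$, and in particular $r_0=1$.

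(1) Adding the inequalities of Proposition \ref{ineq} for $j$ and $j-1$, and using Lemma \ref{ratio}, we get
$$r_j\leq m_j\leq\Lambda(\Lambda-1)^j.$$
The inequality for $j=1$ alone gives
$$2q(X)=r_1\leq1-m_0+m_1\leq(\Lambda-1)^2.$$
Now let $b$ tend to $a$.

(2) Choose $b$ so that $\Lambda<2$. By Lemma \ref{ratio},
$$2>m_0>m_1>\dots>m_n>0.$$
Let $1\leq j<n$, and assume that $r_1=\dots=r_{j-1}=0$. Proposition \ref{ineq} reads
$$r_j+(-1)^j\leq m_j-m_{j-1}+\dots+(-1)^jm_0.$$
The right side is negative if $j$ is odd, and it is less than $m_0<2$ if $j$ is even. In both cases $r_j<1$, so $r_j=0$. By induction $b_j(X)=b_j(\PP^N)$ for all $j<n$. The restriction map is injective in these degrees, so it is an isomorphism.

Let $E$ be a flat bundle of rank $r>0$ and any weight. Proposition \ref{ineq} for $j=1$ gives
\begin{equation}\label{positive}
r_0(E)\geq r_1(E)+r(m_0-m_1)>0.
\end{equation}
By Lemma \ref{zero}, every nonzero finite-dimensional representation of $\pi_1(X)$ has a nonzero invariant vector. Hence every such representation is an iterated extension of trivial ones. These extensions split because $H^1(X,\CC)=0$.

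Finally, let $n\geq3$. Then $b_2(X)=1$, so every line bundle on $X$ is flat of some weight, by Lemma \ref{line}. By \eqref{positive} and Lemma \ref{zero}, it is a power of $\OO_X(1)$.
\end{proof}

\section{Proof of Theorem \ref{ci}}
We first determine the Chern classes of the summands. The use of the first infinitesimal neighbourhood for this purpose comes from \cite{EGPS85} and \cite{BP93}.

\begin{lemma}\label{summand}
If a line bundle $L$ is a direct summand of $\NN$, then $c_1(L)\in\QQ H$.
\end{lemma}
\begin{proof}
Write $I/I^2=L^{-1}\oplus G$. Then
\begin{equation}\label{square}
I^2/I^3=(L^{-1}\otimes I/I^2)\oplus\Sym^2G.
\end{equation}
Let $J\subset I$ be the preimage of $L^{-1}$, and let $K\subset I^2$ be the preimage of $\Sym^2G$. We claim that $J/K$ is a line bundle on $X_2$ which restricts to $L^{-1}$ on $X$.

Let $y\in J$ lift a local generator of $L^{-1}$. By \eqref{square} we have $I^2=yI+K$, so $y$ generates $J/K$. Clearly $I^2y\subset K$. Conversely, suppose that $uy\in K$. Reducing modulo $I^2$ gives $u\in I$, and then \eqref{square} gives $u\in I^2$. So $J/K$ is locally free of rank one over $\OO_{X_2}$. Its restriction to $X$ is $J/(IJ+K)=J/I^2=L^{-1}$, as claimed.

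Applying $d\log$ to the transition functions of $J/K$, we find that $c_1(L)$ lies in the image of
$$H^1(X,\Omega^1_{\PP^N}|_X)\to H^1(X,\Omega^1_X).$$
Since $n\geq2$, Kodaira vanishing gives $H^1(X,\OO_X(-1))=0$. By the Euler sequence, the source of this map has dimension at most one. So its image is spanned by $H$.
\end{proof}

Assume from now on that condition (3) of Theorem \ref{ci} holds. Dualizing, we get a filtration
$$0=G_0\subset G_1\subset\dots\subset G_e=\NN^*,\qquad G_i/G_{i-1}=L_i^{-1},\quad c_1(L_i)=a_iH.$$
If $a_i>a_{i+1}$, then $H^1(X,L_{i+1}\otimes L_i^{-1})=0$ by Kodaira vanishing. In that case $G_{i+1}/G_{i-1}$ splits, and the two factors can be exchanged. We may therefore assume that
$$1\leq a_1\leq\dots\leq a_e,$$
where the first inequality holds because $L_1$ is a quotient of $\NN$. For $y\in\ZZ_{\geq0}^e$ we write $\|y\|=\sum a_iy_i$.

\begin{lemma}\label{integral}
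Each $a_i$ is an integer, and $L_i\cong\OO_X(a_i)$.
\end{lemma}
\begin{proof}
Let $L$ be a line bundle with $c_1(L)=tH$. By Kodaira vanishing and Riemann--Roch, there is a constant $t_0$ such that $h^1(L)=0$ for $t<0$, while $h^1(L)=0$ and $h^0(L)\geq1$ for $t>t_0$. The bundles with $0\leq t\leq t_0$ lie in finitely many components of $\operatorname{Pic}(X)$, so $h^1$ is bounded on them.

By Lemma \ref{line}, we may regard $L_i$ as a flat bundle of weight $a_i$. The bundles $\Sym^l\NN^*\otimes L_i(k)$ for $l\geq0$ are filtered by line bundles $L_{k,y}$, one for each $y\in\ZZ_{\geq0}^e$, with $c_1(L_{k,y})=(k+a_i-\|y\|)H$. By \eqref{subadd} for $j=1$,
$$\dim M^0_k(L_i)\geq\sum_y\big(h^0(L_{k,y})-h^1(L_{k,y})\big).$$
Only $O(k^{e-1})$ vectors $y$ satisfy $0\leq k+a_i-\|y\|\leq t_0$. The number of those with $k+a_i-\|y\|>t_0$ grows like a positive multiple of $k^e$. So $M^0(L_i)\neq0$, and Lemma \ref{zero} applies.
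\end{proof}

\begin{proof}[Proof of Theorem \ref{ci}]
It is clear that (1) implies (2), and (2) implies (3) by Lemma \ref{summand}. Assume (3), with the notation above.

We construct the equations of $X$ one at a time on its formal neighbourhood. Given forms $F_1,\dots,F_i$ vanishing on $X$, let $Y_i\subset\PP^N$ be the scheme they define, let $J_i\subset\OO_{Y_i}$ be the ideal sheaf of $X$, and put
$$A_i=\bigoplus_{k\in\ZZ}\varprojlim_lH^0\big((\OO_{Y_i}/J_i^l)(k)\big).$$
We prove by induction on $i=0,\dots,e$ that the forms can be chosen so that:
\begin{enumerate}
\item[(a)] $F_1,\dots,F_i$ is a regular sequence in $S$, with $\deg F_s=a_s$, and its classes generate $G_i\subset I/I^2$;
\item[(b)] the natural map $S/(F_1,\dots,F_i)\to A_i$ is an isomorphism.
\end{enumerate}
For $i=0$ this is Lemma \ref{zero}. Suppose that it holds for some $i<e$.

\emph{Step 1: the next equation.} By (a), the scheme $Y_i$ is smooth along $X$, and $J_i/J_i^2=\NN^*/G_i$. By Lemma \ref{integral}, the bundle $J_i^l/J_i^{l+1}$ is filtered by the line bundles $\OO_X(-\|y\|)$, where $y_1=\dots=y_i=0$ and $\sum y_s=l$.

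The inclusion of $G_{i+1}/G_i$ is a section of $(J_i/J_i^2)(a_{i+1})$. The successive obstructions to lifting it to an element of $A_i$ lie in the groups
$$H^1\big(X,(J_i^l/J_i^{l+1})(a_{i+1})\big),\qquad l\geq2.$$
They vanish by Kodaira's theorem, since $\|y\|\geq2a_{i+1}$ for all $y$ that occur. By (b), a lift is represented by a form $F_{i+1}$ of degree $a_{i+1}$. The classes of $F_1,\dots,F_{i+1}$ generate $G_{i+1}$.

\emph{Step 2: the size of the cokernel.} The form $F_{i+1}$ is a local coordinate on $Y_i$ at each point of $X$. So multiplication by it gives exact sequences
$$0\to(\OO_{Y_i}/J_i^{l-1})(k-a_{i+1})\to(\OO_{Y_i}/J_i^l)(k)\to(\OO_{Y_{i+1}}/J_{i+1}^l)(k)\to0.$$
Inverse limits of finite-dimensional vector spaces are exact. We obtain an exact sequence of graded $S$-modules
\begin{equation}\label{four}
0\to A_i(-a_{i+1})\xrightarrow{F_{i+1}}A_i\to A_{i+1}\to T(-a_{i+1}),
\end{equation}
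where $T_k=\varprojlim_lH^1((\OO_{Y_i}/J_i^l)(k))$.

In particular $F_{i+1}$ is not a zero divisor on $A_i$, which proves (a) for $i+1$. The ring $R=S/(F_1,\dots,F_{i+1})$ is thus Cohen--Macaulay of dimension $n+e-i$, and it is a subring of $A_{i+1}$.

Since $n\geq2$, we have $H^1(X,\OO_X(t))=0$ for all but finitely many $t$. Hence
\begin{equation}\label{small}
\dim T_k\leq\sum_{y_1=\dots=y_i=0}h^1\big(X,\OO_X(k-\|y\|)\big)=O(k^{e-i-1}).
\end{equation}

\emph{Step 3: the cokernel is zero.} The ring $A_{i+1}$ is a domain, because $X$ is connected and $Y_{i+1}$ is smooth along it. Suppose that $g\in A_{i+1}$ is homogeneous and does not lie in $R$. Then
$$\mathfrak c=\{u\in R: ug\in R\}$$
is a proper homogeneous ideal of $R$. By \eqref{four}, the module $R/\mathfrak c$ embeds in a shift of $T$. By \eqref{small}, its Krull dimension is at most $e-i$. So $\mathfrak c$ has height at least $n\geq2$, and it contains an $R$-regular sequence $u,v$.

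The identity $v\cdot(ug)=u\cdot(vg)$ in $R$ shows that $ug\in uR$. As $A_{i+1}$ is a domain, this gives $g\in R$, a contradiction. Thus $A_{i+1}=R$, which is (b) for $i+1$.

For $i=e$, the scheme $Y_e$ coincides with $X$ in a neighbourhood of $X$. So (b) says that
$$S/(F_1,\dots,F_e)\cong\bigoplus_kH^0(X,\OO_X(k)).$$
Hence $F_1,\dots,F_e$ generate the homogeneous ideal of $X$.
\end{proof}

\end{document}
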